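\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{$\sqrt{\log t}$\,-\,divergence of transport in the hard-disk fluid\\ with colour exchange}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
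\maketitle

\begin{abstract}
We study the infinite planar gas of hard disks in equilibrium, at a small but fixed density. The disks obey Newton's equations, without noise, and carry a passive colour which they exchange at an arbitrarily small rate. We prove that the larger of the shear viscosity $\nu(t)$ and the colour diffusivity $D(t)$ is at least $(\log t)^{1/2-o(1)}$ along a sequence of times. The exponent $1/2$ is the one predicted in [T.~Wainwright, B.~Alder, D.~Gass, Phys.\ Rev.\ A, 1971]. More precisely, $D(t)=(\log t)^{1/2+o(1)}$ if $\nu(t)=o(\sqrt{\log t})$, and $D(t)$ exceeds a positive power of $\log t$ if $\nu(t)=O(\sqrt{\log t})$. The proof requires no ergodic or chaotic property of the dynamics.
\end{abstract}

\section{Introduction}

This paper concerns the transport coefficients of a planar fluid of hard disks in thermal equilibrium. The disks move freely between elastic collisions, the volume is infinite and the density is fixed. According to classical hydrodynamics, a Fourier mode of the transverse momentum with small wave number $k$ relaxes as $e^{-\nu|k|^2t}$, and a mode of a passive colour relaxes as $e^{-D|k|^2t}$. The constants $\nu$ and $D$ are the shear viscosity and the diffusivity.

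The simulations of Alder and Wainwright \cite{AW} indicated that this description fails in the plane, because thermal vortices of every size contribute to transport. Mode-coupling \cite{WAG} and renormalization group \cite{FNS} arguments predict that the coefficients measured over a time $t$ satisfy
\begin{equation}\label{eq:conj}
\nu(t)\approx\sqrt{\log t},\qquad D(t)\approx\sqrt{\log t},\qquad t\to\infty .
\end{equation}
Our main theorem gives a lower bound with this exponent: along a sequence $t\to\infty$,
\begin{equation}\label{eq:intro}
\max\{\nu(t),D(t)\}\ge(\log t)^{1/2-o(1)} .
\end{equation}
This is less than the full conjecture in two respects. First, we do not show that each coefficient diverges separately. Second, we let the disks exchange their colours at a positive rate, as molecules exchange an excitation or a spin, so that self-diffusion is not covered. The exchange has no effect on positions or velocities, and $\nu$ is the viscosity of the usual deterministic hard-disk fluid.

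The rigorous results in the direction of \eqref{eq:conj} that we know from the literature concern stochastic or prescribed velocity fields. Landim, Ram\'irez and Yau \cite{LRY} obtained the lower bound $\log\log t$ for a stochastic lattice gas that conserves momentum. For a Brownian particle in the curl of a frozen Gaussian free field, T\'oth and Valk\'o \cite{TV} proved $\log\log t\lesssim D(t)\lesssim\log t$. The exponent $1/2$ for that model was obtained in \cite{CHT}, the exact order in \cite{CMOW} and a central limit theorem in \cite{ABK}. Gaussian fields evolving by a stochastic heat equation were treated in \cite{FW}. For deterministic hard disks and spheres, linearized hydrodynamics has been derived in the Boltzmann--Grad limit \cite{BGS,BGSS}, where the volume fraction vanishes and the divergence is not seen. Lower bounds on transport for Hamiltonian systems, based on conservation laws, are developed in one dimension in \cite{Doyon}. We refer to \cite{Spohn} for background.

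For hard disks at fixed density the velocity field is neither Gaussian nor Markov, and its correlations at different times are unknown. We use only its law at one time, the finite speed at which perturbations propagate, and the two-point function that defines $\nu$. Following the variational approach to advection and diffusion \cite{FP}, we bound $D$ by constructing fields $G$ and $H$ such that the material derivative of $G$ is the divergence of $H$. We add the velocity field one block of scales at a time. Each step is a two-scale expansion like that of \cite{CMOW}, but it goes from large to small scales and uses only the part of the block that varies slowly in time. If the viscosity is not too large, this is almost the whole block.

The construction reduces the problem to a product of dependent random $4\times4$ matrices. There are about $\log\log t$ of them, so, as in the recursion of \cite{CHT}, each step has to be estimated with the right constant. Sound waves, which would spoil this constant, are removed at the end by an exact change of variables.

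\subsection*{Organization of the article}
Section~\ref{sec:model} contains the definitions and the statements. Section~\ref{sec:prelim} introduces the smoothed fields and relates them to functions on the disks. The recursive construction is carried out in Section~\ref{sec:rec}, and the main theorems are deduced from it in Section~\ref{sec:proof}. The propagation estimates are proved in Appendix~\ref{app}.

\section{The model and main result}\label{sec:model}

The disks have unit mass and diameter. Under $\PP$, their centres $x_a$ are distributed according to the hard-core Gibbs state on $\R^2$ with activity $z$, and their velocities $v_a$ are independent standard Gaussian vectors. We write $\E$ for the expectation and $\rho$ for the number of disks per unit area. By Alexander's theorem \cite{Al}, for almost every initial configuration the equations of motion have a unique regular solution $(x_a(t),v_a(t))_{t\in\R}$. Its collisions are binary and locally finite in number. The resulting flow preserves $\PP$ and commutes with Euclidean motions.

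Given the trajectories, disks $a$ and $b$ exchange colours at rate $\gamma_{ab}=\gamma(|x_a(t)-x_b(t)|)$.

\begin{assumption}\label{ass}
The activity $z$ is positive and smaller than an absolute constant $z_0$. The function $\gamma$ is bounded and non-increasing, $\int_{\R^2}\gamma(|x|)|x|^2\dd x<\infty$, and $\gamma(r)\ge\gamma_0e^{-r/\gamma_0}$ for some $\gamma_0>0$.
\end{assumption}

This assumption is always in force. It allows, for instance, any positive multiple of $e^{-r}$ or of $(1+r)^{-6}$. Colour correlations are described by a single tag, which sits on a disk $a_t$ and jumps from $a$ to $b$ at rate $\gamma_{ab}$. Let $Y_t=x_{a_t}(t)$. We write $\mathbf P$ and $\mathbf E$ for the joint law of the fluid and the tag, when the fluid starts from the Palm measure and $Y_0=0$. The diffusivity is defined in the sense of Laplace transform:
\[
D(t)=\frac1{4t^2}\int_0^\infty e^{-s/t}\,\mathbf E|Y_s|^2\dd s=\frac{\mathbf E|Y_{\mathfrak e(t)}|^2}{4t},
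\]
where $\mathfrak e(t)$ is an independent exponential time with mean $t$.

For a divergence-free Schwartz vector field $f$, let $\mathcal P_t(f)=\sum_av_a(t)\cdot f(x_a(t))$. The correlation function $S$ of the transverse momentum is defined by
\[
\E[\mathcal P_t(f)\mathcal P_0(f)]=\frac{\rho}{(2\pi)^2}\int_{\R^2}S(k,t)\,|\hat f(k)|^2\dd k .
\]
It is real and radial in $k$, and $S(k,0)=1$. We take the version that is continuous for $k\ne0$ (see Section~\ref{sec:prelim}), and set
\begin{equation}\label{eq:nu}
\nu(t)=\sup_{0<|k|\le t^{-1/2}}\ \sup_{0\le s\le t}\frac{1-S(k,s)}{|k|^2t}.
\end{equation}
By conservation of momentum, $2(1-S(k,s))/|k|^2$ is the variance per disk of the shear stress at wave number $k$, integrated over $[0,s]$. Thus \eqref{eq:nu} is Helfand's form \cite{He} of the Green--Kubo viscosity, maximized over wavelengths above the diffusive length. If $S(k,t)=e^{-\nu|k|^2t}$, then $\nu(t)=\nu$.

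\subsection{Main result}

\begin{thm}\label{th:main}
Either $\limsup_{t\to\infty}\nu(t)/\sqrt{\log t}>0$, or $D(t)=(\log t)^{1/2+o(1)}$ as $t\to\infty$. In particular,
\[
\limsup_{t\to\infty}\frac{\log\big(\nu(t)+D(t)\big)}{\log\log t}\ge\frac12 .
\]
\end{thm}

We deduce this from a more precise statement, which involves $S$ only on the time scale on which \eqref{eq:conj} predicts that it decays. For $\tau>0$ let
\[
\Theta(\tau)=\limsup_{k\to0}\ \sup\Big\{1-S(k,t):\ 0\le t\le\frac{\tau}{|k|^2\sqrt{|\log|k||}}\Big\}.
\]

\begin{thm}\label{th:fine}
Suppose that $\Theta(0+)=0$. Then there are $\beta>0$ and $C<\infty$ such that
\begin{equation}\label{eq:lower}
\lim_{t\to\infty}\mathbf P\big(|Y_{\mathfrak e(t)}|^2\le t(\log t)^{2\beta}\big)=0
\end{equation}
and
\begin{equation}\label{eq:upper}
\mathbf E|Y_t|^2\le Ct(\log t)^{1-2\beta},\qquad t\ge2 .
\end{equation}
If $\Theta\equiv0$, these statements hold for every $\beta\in(0,1/4)$.
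\end{thm}

\begin{remark}
By \eqref{eq:nu},
\begin{equation}\label{eq:Thetanu}
\Theta(\tau)\le\sqrt2\,\tau\limsup_{t\to\infty}\frac{\nu(t)}{\sqrt{\log t}} .
\end{equation}
Hence $\Theta(0+)=0$ if the viscosity has the order predicted in \eqref{eq:conj}, and the tag is then superdiffusive by a power of $\log t$. Note that \eqref{eq:lower} concerns the typical displacement, so the divergence is not due to rare events.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, a \emph{field} is a random function of $(x,t)$ that is stationary under space-time shifts, and $\|\cdot\|_p$ is the $L^p(\PP)$ norm of its value at a point. We write $J$ for the rotation by $\pi/2$, $\nabla^\perp=J\nabla$ and $\iota=\sqrt{-1}$. Superscripts $1,2$ on vectors denote components.

We choose $z_0<1/(4\pi)$ so small that the following standard facts hold; see \cite[Chapter~4]{Ru} and \cite{HT}.
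\begin{itemize}
\item[(G1)] The Gibbs state is unique and its $l$-point correlation function is at most $z^l$. A ball of radius $r$ is empty with probability at most $Ce^{-cr^2}$.
\item[(G2)] The truncated correlation functions of all orders are integrable. Consequently, for $p<\infty$, $\|\sum_af(x_a)-\rho\int f\|_p\le C_p(\|f\|_{L^2}+\|f\|_{L^\infty})$.
\item[(G3)] If $X,X'$ are bounded by $1$ and depend on the configuration in two balls of radius $R$ whose centres are at least $3R$ apart, then $|\Cov(X,X')|\le Ce^{-cR}$.
\end{itemize}

Let $K$ be the probability density proportional to $\exp(-\frac2{\gamma_0}\sqrt{1+|x|^2})$. Each derivative of $K$ is bounded by a multiple of $K$, and $K*K(x)\lesssim\gamma(|x|)$. Moreover $\hat K>0$, because $K$ is a mixture of Gaussians. Put
\[
K_a=\rho^{-1}K(x-x_a(t)),\qquad n=\sum_aK_a,\qquad j=\sum_aK_av_a .
\]
Then $\partial_tn+\nabla\cdot j=0$, $\E n=1$ and $|\nabla n|\lesssim n$. The hard core gives $n\lesssim1$, and $1/n$ has all moments by (G1).

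We identify Fourier multipliers with their symbols. Let $\fm(k)$ be a spatial multiplier such that $\hat f=\fm\hat K$ is a Schwartz function. Given the positions, $\fm j$ is Gaussian, and the hard core gives $\sum_a|f(x_a)|^2\lesssim\|f\|^2_{H^2}$. Together with (G2), this shows that for $2\le p<\infty$
\begin{equation}\label{eq:static}
\|\fm j\|_p\le C\sqrt p\,[\fm],\qquad\|\fm(n-1)\|_p\le C_p[\fm],\qquad[\fm]^2:=\int\frac{|\fm(k)|^2}{(1+|k|)^8}\dd k .
\end{equation}

By Lemma~\ref{lem:cov}(a), the covariance $\mathcal C(x,t)=\E[j(x,t)\otimes j(0,0)]$ satisfies
\begin{equation}\label{eq:moment}
\int(1+|x|)\,|\mathcal C(x,t)|\dd x\lesssim(1+|t|)^{12}.
\end{equation}
The continuous version of $S$ is $S(k,t)=\rho\hat K(k)^{-2}\,e\cdot\hat{\mathcal C}(k,t)e$, where $e=Jk/|k|$. As a function of $t$, it is the characteristic function of a symmetric probability measure $\mu_k(\mathrm d\omega)$.

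Let $\xi=\Delta^{-1}\operatorname{curl}j$ be the stream function. It is not a stationary field, but $\fm\xi$ is one if the symbol $\fm(k,\omega)$ vanishes for $k$ near $0$. In that case
\begin{equation}\label{eq:spectral}
\|\fm\xi\|_2^2=\frac1{(2\pi)^2\rho}\iint|\fm(k,\omega)|^2\,\frac{\hat K(k)^2}{|k|^2}\,\mu_k(\mathrm d\omega)\dd k .
\end{equation}

\begin{lem}\label{lem:mu}
Suppose that $\Theta(0+)=0$. Then, for $\kappa>0$,
\begin{equation}\label{eq:mu1}
\limsup_{k\to0}\mu_k\big(|\omega|>\kappa|k|^2\sqrt{|\log|k||}\big)\le2\Theta(2/\kappa).
\end{equation}
Moreover, for $0<|k|,w\le1$,
\begin{equation}\label{eq:mu2}
\mu_k(|\omega|>w)\lesssim|k|\,w^{-12}.
\end{equation}
\end{lem}

\begin{proof}
The truncation inequality $\mu_k(|\omega|>w)\le2\sup_{0\le t\le2/w}(1-S(k,t))$ gives \eqref{eq:mu1}. By \eqref{eq:moment}, $S(k,t)$ is Lipschitz in $|k|\in(0,1]$ with constant $C(1+t)^{12}$. It tends to $1$ as $k\to0$ for fixed $t$, because $\Theta(0+)=0$. Thus $1-S(k,t)\lesssim|k|(1+t)^{12}$, and \eqref{eq:mu2} follows from the same inequality.
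\end{proof}

We next consider functions $u_a(t)$ on the disks, determined by the trajectories and covariant under time shifts. Under a spatial shift by $y$ they will be either invariant or multiplied by a phase $e^{\iota k\cdot y}$. We write $\langle\cdot\rangle$ for the Palm expectation of an invariant quantity, and a dot for the time derivative. Let
\[
(\cL u)_a=\sum_b\gamma_{ab}(u_b-u_a),\qquad\cE(u,w)=\frac12\Big\langle\sum_b\gamma_{ab}(u_b-u_a)(w_b-w_a)\Big\rangle,\qquad\cE(u)=\cE(u,\bar u).
\]
The total jump rate is bounded, so $\langle|\cL u|^2\rangle\lesssim\cE(u)$. The mass transport principle has three consequences that we use freely. First, $\langle w\cL u\rangle=-\cE(u,w)$. Second, the time derivative of an invariant quantity has mean zero. Third, the fluid seen from the tag is stationary under $\mathbf P$, since the transition probabilities of the tag are doubly stochastic.

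To pass between functions $u$ on the disks and functions $f$ of $(x,t)$, set
\[
\tilde u=\frac1n\sum_aK_au_a,\qquad\cJ_u=\sum_aK_a(u_a-\tilde u)v_a,\qquad f_a(t)=(K*f)(x_a(t),t).
\]
Campbell's formula gives $\langle u_af_a\rangle=\E[n\tilde uf]$ and
\begin{equation}\label{eq:campbell}
\langle u_a\dot f_a\rangle=\E\big[\tilde u\,(n\partial_tf+j\cdot\nabla f)+\cJ_u\cdot\nabla f\big],
\end{equation}
whenever the products are invariant and integrable. The next lemma is the only place where the lower bound on $\gamma$ is needed.

\begin{lem}\label{lem:interp}
For $1\le r<2$, one has $\|\tilde u\|_r\lesssim\langle|u|^2\rangle^{1/2}$ and
\[
\|\nabla\tilde u\|_r+\|\cJ_u\|_r\lesssim\cE(u)^{1/2},\qquad\|\partial_t\tilde u\|_r\lesssim\cE(u)^{1/2}+\langle|\dot u|^2\rangle^{1/2}.
\]
If $|\nabla f|$ is stationary, then $\cE(f)\lesssim\|\nabla f\|_2^2$.
\end{lem}

\begin{proof}
The first bound follows from $\E[n|\tilde u|^2]\le\langle|u|^2\rangle$ and H\"older's inequality. Let
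\[
V=\sum_{a,b}K_aK_b|u_a-u_b|^2=2n\sum_aK_a|u_a-\tilde u|^2 .
\]
Since $K*K\lesssim\gamma$, we have $\E V\lesssim\cE(u)$. Now
\[
n\nabla\tilde u=\sum_a\nabla K_a\,(u_a-\tilde u),\qquad n\partial_t\tilde u=\sum_aK_a\dot u_a-\sum_av_a\cdot\nabla K_a\,(u_a-\tilde u).
\]
By Cauchy--Schwarz, $\cJ_u$ and the two sums containing $u_a-\tilde u$ are bounded by a multiple of $(V/n)^{1/2}(\sum_aK_a(1+|v_a|^2))^{1/2}$. The factors other than $V^{1/2}$ have all moments, so H\"older's inequality applies again.

For the last claim, note that $|K*\nabla f|^2(y)\lesssim(K*|\nabla f|^2)(y')$ if $|y-y'|\le3$. Group the pairs $(x_a,x_b)$ according to the unit squares that contain them, and integrate $K*\nabla f$ from $x_a$ to $x_b$. Each square contains a bounded number of disks, so
\[
\cE(f)\lesssim\sum_{y\in\mathbb Z^2}\gamma\big((|y|-2)_+\big)(|y|+2)^2\int_0^1\E(K*|\nabla f|^2)(\theta y)\dd\theta\lesssim\|\nabla f\|_2^2 .\qedhere
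\]
\end{proof}

\section{The transport equation and the diffusivity}\label{sec:rec}

From now on $\Theta(0+)=0$. Let $\lambda>0$ be small and set $L_0=\lambda^{-1/10}$. Fix a smooth non-increasing function $\chi$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $Q_r=\chi(r|k|)$ and $Q=Q_{L_0^{25}}$. With
\begin{equation}\label{eq:physical}
\Pi=(1-Q)\nabla\Delta^{-1}(n-1),\qquad\psi=(1-Q)\xi,\qquad n^\flat=Q(n-1),\qquad j^\flat=Qj,
\end{equation}
the continuity equation gives
\begin{equation}\label{eq:background}
n=1+\nabla\cdot\Pi+n^\flat,\qquad j=\nabla^\perp\psi-\partial_t\Pi+j^\flat .
\end{equation}
By \eqref{eq:static}, $\|\Pi\|_p+\|\psi\|_p\lesssim|\log\lambda|^{1/2}$ and $\|n^\flat\|_p+\|j^\flat\|_p\lesssim\lambda^{5/2}$.

More generally, we call \emph{background} any quadruple of fields $(\Pi,\psi,n^\flat,j^\flat)$, and define its density $n$ and current $j$ by \eqref{eq:background}. The \emph{physical background} is \eqref{eq:physical}. Let $m\in\{0,1\}$. A scalar field $g$ and a vector field $H$ form an \emph{$m$-admissible pair} if there are a vector field $\cW$ and a scalar field $\sigma$, called potentials, such that
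\begin{equation}\label{eq:adm}
ng=\nabla\cdot\cW+m\Pi^1,\qquad H-jg=(1-m)e_1-m\psi e_2+\partial_t\cW+\nabla^\perp\sigma .
\end{equation}
We always write $G=mx^1+g$. If $\partial_tn+\nabla\cdot j=0$, then \eqref{eq:background} and \eqref{eq:adm} imply the transport equation
\begin{equation}\label{eq:transport}
n\partial_tG+j\cdot\nabla G=\nabla\cdot H+m\,e_1\cdot j^\flat .
\end{equation}
All the fields below are smooth in $x$. Those that we differentiate in time are absolutely continuous in $t$, and all the derivatives that occur have finite moments of every order.

The case $m=0$ of the following theorem will give \eqref{eq:lower}, and the case $m=1$ will give \eqref{eq:upper}.

\begin{thm}\label{th:pair}
There are $\beta>0$ and $q>2$ such that, for small $\lambda$ and $m\in\{0,1\}$, the physical background has an $m$-admissible pair with
\[
\|\nabla G\|_q+\|H\|_q\lesssim|\log\lambda|^{\frac m2-\beta},\qquad\|g\|_q+\|\cW\|_q+\|\sigma\|_q\lesssim\lambda^{-1/3}.
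\]
If $\Theta\equiv0$, every $\beta\in(0,1/4)$ is allowed, with $q$ depending on $\beta$.
\end{thm}

\subsection{Recursive estimates}

We use two operations on admissible pairs.

\begin{lem}\label{lem:ops}
Let $(g,H)$ be $m$-admissible for a background with density $n$ and current $j$.
\begin{itemize}
\item[(A)] If $n=1$, then for any fields $W,\varsigma$ the pair
\[
g+\nabla\cdot W,\qquad H+\partial_tW+j\,\nabla\cdot W+\nabla^\perp\varsigma
\]
is $m$-admissible, with potentials $\cW+W$ and $\sigma+\varsigma$.
\item[(B)] Add $(\Pi',\psi',n',j')$ to the background. Let $n_+,j_+$ be the new density and current, and suppose that $n_+>0$. Then
\[
g_+=g+\frac{\Pi'\cdot\nabla G-n'g}{n_+},\qquad H_+=H+\Pi'\partial_tg-\psi'\nabla^\perp G+j'g+j_+(g_+-g)
\]
is $m$-admissible for the new background, with potentials $\cW+\Pi'g$ and $\sigma-\psi'g$.
\end{itemize}
\end{lem}

\begin{proof}
Part (A) is immediate. For (B), insert $n_+=n+\nabla\cdot\Pi'+n'$ and $j_+=j+\nabla^\perp\psi'-\partial_t\Pi'+j'$ to get
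\begin{align*}
n_+g_+&=ng+\nabla\cdot(\Pi'g)+m\,e_1\cdot\Pi',\\
H_+-j_+g_+&=H-jg+\partial_t(\Pi'g)-\nabla^\perp(\psi'g)-m\psi'e_2 .\qedhere
\end{align*}
\end{proof}

The construction depends on parameters $0<\delta<\eps<1$, $\kappa>0$ and $0<\alpha\le1$, which will be fixed independently of $\lambda$. Define
\[
\ell_i=(1-\eps)^i\log L_0,\qquad L_i=e^{\ell_i},\qquad d_i=\sqrt{\frac{\ell_i}{2\pi\rho}},\qquad\Omega_i=\kappa\sqrt{\ell_i}.
\]
Let $I$ be the last index with $\ell_I\ge(\log\ell_0)^3$. Then $I\lesssim\log\ell_0$ and $\ell_I\lesssim(\log\ell_0)^3$. With the space-time cut-offs $P_i=\chi(L_i|k|)\chi(L_i^2|\omega|/\Omega_i)$, set
\begin{gather*}
\Psi_i=P_i\psi,\qquad\zeta_i=(1-Q_{L_i^{25}})(P_{i+1}-P_i)\xi,\\
\phi_i=-|k|^{-2}\big(Q_{L_{i+1}}-Q_{L_i^{1-\delta}}\big)\,\chi\Big(\frac{|\omega|}{\Omega_i|k|^2}\Big)\xi,\qquad\Gamma_i=\nabla^2\phi_i .
\end{gather*}
Here $\zeta_i$ is the $i$-th block of the stream function. The field $\tr\Gamma_i$ is its slowly varying part, separated by a gap from the earlier blocks.

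We define $m$-admissible pairs $(g_i,H_i)$ for the backgrounds $(0,\Psi_i,0,0)$. Start from $g_0=0$ and $H_0=(1-m)e_1-m\Psi_0e_2$, with zero potentials. Given $(g_i,H_i)$, apply (A) with
\[
W_i=-\alpha d_i^{-2}\phi_iJH_i,\qquad\varsigma_i=\nabla\phi_i\cdot\nabla G_i,
\]
and then (B) with the increment $(0,\Psi_{i+1}-\Psi_i,0,0)$. This gives
\begin{equation}\label{eq:step}
\begin{aligned}
G_{i+1}&=G_i+\nabla\cdot W_i,\\
H_{i+1}&=H_i+\partial_tW_i+\nabla^\perp\Psi_i\,(\nabla\cdot W_i)+\nabla^\perp\varsigma_i-(\Psi_{i+1}-\Psi_i)J\nabla G_{i+1}.
\end{aligned}
\end{equation}
Let $Z_i=(d_i\nabla G_i,H_i)$, a field with values in $\R^2\times\R^2$, and normalize the blocks by
\[
\bar\Gamma_i=\Gamma_i/d_i,\qquad\bar\zeta_i=\zeta_i/d_i,\qquad\bar\phi_i=\partial_t\phi_i/d_i^2 .
\]
We will see that $Z_{i+1}$ is very close to $T_iZ_i$, where
\begin{equation}\label{eq:T}
T_i\begin{pmatrix}y_1\\y_2\end{pmatrix}=\begin{pmatrix}\sqrt{1-\eps}\,(y_1-\alpha\bar\Gamma_iJy_2)\\(1+\alpha A_i)y_2+B_iy_1\end{pmatrix},\qquad
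\begin{aligned}A_i&=\bar\zeta_iJ\bar\Gamma_iJ-\bar\phi_iJ,\\B_i&=J\bar\Gamma_i-\bar\zeta_iJ.\end{aligned}
\end{equation}
The central estimate is the following, in which $|\cdot|$ is the operator norm.

\begin{thm}\label{th:product}
The parameters can be chosen so that, for some $\beta>0$ and $q>2$ and all small $\lambda$,
\[
\big\|\,|T_{I-1}\cdots T_0|\,\big\|_q\lesssim(\ell_I/\ell_0)^\beta .
\]
If $\Theta\equiv0$, this can be done for every $\beta\in(0,1/4)$.
\end{thm}

\subsection{Generalities about the blocks}

We compare $\bar\Gamma_i$ with the following field, which depends on the configuration at a single time:
\[
\bar\Gamma_i^0=d_i^{-1}\,\frac{k\otimes k}{|k|^2}\,(Q_{L_{i+1}}-Q_{L_i})\,\xi .
\]
Let $\GG$ be the centred Gaussian symmetric $2\times2$ matrix for which $\E[\GG\otimes\GG]$ is the average of $e^{\otimes4}$ over unit vectors $e$. With $\vartheta=\tr\GG$,
\begin{equation}\label{eq:G}
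\E\vartheta^2=1,\qquad\E[\vartheta\GG]=\E[\GG^2]=\tfrac12\mathrm{Id}.
\end{equation}

\begin{lem}\label{lem:blocks}
The following statements hold as $\lambda\to0$, uniformly in $i<I$. The constants $C$ do not depend on $\eps,\delta,\kappa$.
\begin{itemize}
\item[(a)] For $p\ge2$, the fields $\bar\zeta_i$, $\bar\Gamma_i$, $\bar\Gamma_i^0$, $\kappa^{-1}\bar\phi_i$, $L_i^{\delta-1}\nabla\phi_i$ and $L_i^{2\delta-2}\phi_i$ have $L^p$ norm at most $Cp^C$.
\item[(b)] $\|\bar\zeta_i-\tr\bar\Gamma_i^0\|_2=o(1)$, and $\|\bar\Gamma_i-\bar\Gamma_i^0\|_2^2\le C(\delta+\Theta(2/\kappa))+o(1)$.
\item[(c)] For fixed $M$, the values at the origin of $\bar\Gamma^0_i,\dots,\bar\Gamma^0_{i+M-1}$ converge in law to independent copies of $\sqrt\eps\,\GG$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The kernels of the $P_i$ are bounded in $L^1$, so \eqref{eq:static} gives the bounds on $\bar\zeta_i$ and $\bar\Gamma_i^0$. The symbols $\chi(|\omega|/|k|^2)$ and $(\omega/|k|^2)\chi(|\omega|/|k|^2)$ satisfy
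\[
|k_1|^{l_1}|k_2|^{l_2}|\omega|^{l_3}\,|\partial_{k_1}^{l_1}\partial_{k_2}^{l_2}\partial_\omega^{l_3}\fm|\le C_{l_1,l_2,l_3}.
\]
By the Marcinkiewicz theorem \cite[Section~6.2]{Gr}, they have norm at most $Cp^C$ on $L^p(\R^3)$. This norm is unchanged when $\omega$ is replaced by $\omega/\Omega_i$. After multiplication by a smooth cut-off $Q_r-Q_{r'}$ equal to $1$ on the block, the kernels are integrable. Convolution with an integrable kernel has no larger norm on stationary fields than on $L^p(\R^3)$, by transference \cite{CW}. Each remaining field is the image under one of these operators of a single-time field, which we bound by \eqref{eq:static}.

(b) By \eqref{eq:spectral}, $\ell_i\|\bar\zeta_i-\tr\bar\Gamma_i^0\|_2^2\lesssim U_i+U_{i+1}$, where
\[
U_i=\int_{|k|\le2/L_i}\mu_k\big(|\omega|>\Omega_iL_i^{-2}\big)\frac{\mathrm dk}{|k|^2}.
\]
By \eqref{eq:mu2},
\begin{equation}\label{eq:lowfast}
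\int_{|k|\le2L_i^{-25}}\mu_k\big(|\omega|>\Omega_iL_i^{-2}\big)\frac{\mathrm dk}{|k|^2}\lesssim L_i^{-1}.
\end{equation}
For $2L_i^{-25}\le|k|\le(\ell_iL_i)^{-1}$, the ratio of $\Omega_iL_i^{-2}$ to $|k|^2\sqrt{|\log|k||}$ tends to infinity uniformly. By \eqref{eq:mu1} and $\Theta(0+)=0$, this region contributes $o(\ell_i)$ to $U_i$. The remaining region contributes $O(\log\ell_i)$. This proves the first claim.

For the second claim we use \eqref{eq:spectral} again. The gap $L_i^{-1}\le|k|\le2L_i^{\delta-1}$ contributes at most $C\delta+o(1)$. In the rest of the block $|\log|k||\le\ell_i$, so by \eqref{eq:mu1} the time filter removes a mass at most $2\Theta(2/\kappa)+o(1)$ from $\mu_k$.

(c) Given the positions, these matrices are jointly Gaussian and centred. Each conditional covariance has the form $\sum_af(x_a)\cdot f'(x_a)$, where $f,f'$ are bounded in $L^2$. Their supremum norms tend to $0$, since $\int_{|k|\le2/L}|k|^{-1}\dd k\lesssim1/L$. By (G2), the conditional covariance differs from its mean by $o(1)$ in probability. By \eqref{eq:spectral} and the choice of $d_i$, the mean tends to $\eps\,\E[\GG\otimes\GG]$ for equal indices, and to $0$ for distinct indices.
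\end{proof}

We call a quantity \emph{moderate} if, for each $p<\infty$, its $L^p$ norm is $O(\exp(C(\log\ell_0)^2))$ for some $C$. We call it \emph{negligible} if this norm is $O(\exp(-c(\log\ell_0)^3))$ for some $c>0$. The constants may depend on $p$ and on the parameters, but not on $\lambda$ or $i$. Every negative power of $L_i$ is negligible, and so is the product of a moderate and a negligible quantity.

By Lemma~\ref{lem:blocks}(a) and H\"older's inequality, a product of $O(I)$ of the fields $\bar\zeta_i,\bar\Gamma_i,\bar\phi_i$ is moderate. We will also use Bernstein's inequality: if the frequencies of a field in some variable are bounded by $w$, then differentiating in that variable multiplies its $L^p$ norm by at most $Cw$, with $C$ independent of $p$.

\begin{lem}\label{lem:recursion}
The fields $g_i,H_i$ have spectrum in $\{|k|\le5/L_i,\ |\omega|\le\ell_i/L_i^2\}$. The fields $Z_i$ are moderate, and $Z_I-T_{I-1}\cdots T_0Z_0$ is negligible.
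\end{lem}

\begin{proof}
The fields $\phi_i$ and $\Psi_{i+1}$ have spectrum in $\{|k|\le2/L_{i+1},\ |\omega|\le8\Omega_i/L_{i+1}^2\}$. Each term of \eqref{eq:step} contains at most two such factors, and the frequencies of the other factors are smaller by a power of $L_i$. The first claim follows by induction.

Expand the derivatives in \eqref{eq:step}, and replace $\Psi_{i+1}-\Psi_i$ by $\zeta_i$. The terms that contain neither $\nabla^\perp\Psi_i$ nor a derivative of $Z_i$ add up to $T_iZ_i$. The other terms are bounded, up to a factor $C\ell_0(1+|\zeta_i|)$, by
\[
|\nabla\phi_i||\nabla Z_i|+|\phi_i|\big(|\nabla^2Z_i|+|\partial_tZ_i|\big)+|\nabla\Psi_i|\big(|\nabla\phi_i||Z_i|+|\phi_i||\nabla Z_i|\big).
\]
By Lemma~\ref{lem:blocks}(a) and Bernstein's inequality, their $L^p$ norm is at most $L_i^{-\delta}(r\ell_0)^C\|Z_i\|_{p'}$ when $1/p=1/p'+1/r$. The same estimates, without the replacement, give $\|Z_{i+1}\|_p\le(r\ell_0)^C\|Z_i\|_{p'}$. Iterating this with $r=2pI$ shows that $Z_i$ is moderate.

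The error made in the replacement involves
\[
\Psi_{i+1}-\Psi_i-\zeta_i=(Q_{L_i^{25}}-Q)(P_{i+1}-P_i)\xi .
\]
This field has $L^2$ norm $O(L_i^{-1/2})$ by \eqref{eq:lowfast}, and $L^p$ norm $O(\sqrt{\ell_0})$ by \eqref{eq:static}. By interpolation it is negligible. Therefore $Z_{i+1}-T_iZ_i$ is negligible. Multiplying by the moderate matrix $T_{I-1}\cdots T_{i+1}$ and summing over $i$ gives the last claim.
\end{proof}

Because of the time filters, neighbouring blocks may be strongly dependent. Distant blocks, however, decouple. Let $N$ be the least integer with $(1-\eps)^N\le1/30$.

\begin{lem}\label{lem:factor}
Fix $p\ge1$, an integer $M$ and a matrix norm. Consider intervals of indices in $[0,I)$, each of length at most $M$, with at least $N$ indices between any two of them. Let $X_l$ be the $p$-th power of the norm of the ordered product of the $T_i$ over the $l$-th interval. Then $\E\prod_lX_l-\prod_l\E X_l$ is negligible.
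\end{lem}

\begin{proof}
Let $X$ be the last factor and $X_-$ the product of the others. Let $i_0$ be the largest index that occurs in $X_-$, let $i_1$ be the smallest index in $X$, and put $L=L_{i_1}$. Then $L^{30}\le L_{i_0+1}$. By Bernstein's inequality, $L_{i_0+1}|\nabla X_-|$ is moderate. Hence $X_-(x)-X_-(0)$ is negligible, uniformly for $|x|\le L^{29}$.

Let $\bar X$ be the average of $X$ over this ball. By stationarity, $\E[X_-X]$ differs negligibly from $\E[X_-(0)\bar X]$. The symbols that express $\bar\zeta_i,\bar\Gamma_i,\bar\phi_i$ in terms of $j$, for $i\ge i_1$, are supported in the unit ball and are $O(L^{25})$. Each derivative in $k$ costs at most a factor $CL^{25}$, and each derivative in $\omega$ a factor $CL^2$. Their kernels therefore satisfy the hypothesis of Lemma~\ref{lem:cov}(b), which gives $\|\bar X-\E X\|_2\lesssim L^{-1/2}$.

It follows that $\E[X_-X]-\E X_-\,\E X$ is negligible. We repeat the argument at most $I$ times. This multiplies the errors by at most $C^I$, which is moderate.
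\end{proof}

\subsection{Proof of Theorem \ref{th:product}}

Every symmetric $2\times2$ matrix $\Gamma$ satisfies
\begin{equation}\label{eq:alg}
J\Gamma+\Gamma J=(\tr\Gamma)J,\qquad J\Gamma J=\Gamma-(\tr\Gamma)\mathrm{Id}.
\end{equation}

\begin{proof}[Proof when $\Theta\equiv0$]
Take $\alpha=1$ and $\kappa=\delta$. Let $\cT$ be the matrix \eqref{eq:T} with $(\bar\Gamma_i,\bar\zeta_i,\bar\phi_i)$ replaced by $(\sqrt\eps\,\GG,\sqrt\eps\,\vartheta,0)$. By \eqref{eq:alg},
\[
\cT y=\Big(\sqrt{1-\eps}\,\big(y_1-\sqrt\eps\,\GG Jy_2\big),\ \ y_2-\sqrt\eps\,\GG Jy_1-\eps\vartheta(\vartheta-\GG)y_2\Big).
\]
Odd moments of $\GG$ vanish, so \eqref{eq:G} gives
\begin{align*}
\E|\cT y|^2&=(1-\eps)\Big(|y_1|^2+\frac\eps2|y_2|^2\Big)+(1-\eps)|y_2|^2+\frac\eps2|y_1|^2+O(\eps^2)|y|^2\\
&=\Big(1-\frac\eps2+O(\eps^2)\Big)|y|^2 .
\end{align*}
Let $\beta<\beta'<1/4$. We can therefore fix first $\eps$, and then $p>2$, such that $\|\cT y\|_p\le(1-\eps)^{\beta'}|y|$ for all $y$. For independent copies of $\cT$, successive conditioning and a sum over the four basis vectors give
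\[
\big\|\,|\cT_M\cdots\cT_1|\,\big\|_p\le4(1-\eps)^{\beta'M}.
\]

Fix $q'\in(2,p)$ and let $1/r=1/q'-1/p$. By Lemma~\ref{lem:blocks}(a), a product of $N$ consecutive matrices $T_i$ has $L^r$ norm at most some $C_0$, which does not depend on $\delta$. Choose $M\ge N$ such that
\[
5C_0(1-\eps)^{\beta'M}\le(1-\eps)^{\beta(M+N)}.
\]
We choose $\delta$ last. By Lemma~\ref{lem:blocks}(a),(b) and interpolation, the fields $\bar\Gamma_i-\bar\Gamma_i^0$, $\bar\zeta_i-\tr\bar\Gamma_i^0$ and $\bar\phi_i$ tend to $0$ in every $L^{p'}$, $p'<\infty$, when $\lambda\to0$ and then $\delta\to0$. In view of Lemma~\ref{lem:blocks}(c), we can fix $\delta$ so that, for small $\lambda$, every product of $M$ consecutive $T_i$ has $L^p$ norm at most $5(1-\eps)^{\beta'M}$.

Divide $[0,I)$ into alternating intervals of lengths $M$ and $N$, say $l$ of each kind, followed by fewer than $M+N$ indices. Bound the norm of the product by the product of the norms over the intervals. Separate the two kinds of intervals by H\"older's inequality with exponents $p$ and $r$, and apply Lemma~\ref{lem:factor} to each kind. Up to a negligible term, the product over these $2l$ intervals has $L^{q'}$ norm at most
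\[
\big(5C_0(1-\eps)^{\beta'M}\big)^l\lesssim(1-\eps)^{\beta I}=(\ell_I/\ell_0)^\beta .
\]
The remaining factors have bounded moments, so the theorem holds for any $q\in(2,q')$.
\end{proof}

\begin{proof}[Proof when $\Theta(0+)=0$]
We now take $\eps\ge29/30$, so that $N=1$. By \eqref{eq:alg}, the symmetric part of $A_i$ is $\bar\zeta_i(\bar\Gamma_i-\tr\bar\Gamma_i)$. Let $\Lambda_i$ be its largest eigenvalue. The traceless part $\GG^\circ$ of $\GG$ is independent of $\vartheta$ and satisfies $\E|\GG^\circ|^2=1/4$. The largest eigenvalue of $\vartheta(\GG-\vartheta)$ is $|\vartheta||\GG^\circ|-\vartheta^2/2$, and its mean is at most
\[
\tfrac12\sqrt{2/\pi}-\tfrac12<-\tfrac1{10}.
\]
By Lemma~\ref{lem:blocks}, we can fix $\delta$ small and $\kappa$ large, independently of $\eps$, so that $\E\Lambda_i\le-1/20$ for small $\lambda$. Since $|1+\alpha A_i|^2\le1+2\alpha\Lambda_i+\alpha^2|A_i|^2$, we obtain
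\[
\big\|\,|1+\alpha A_i|\,\big\|_6\le1-\alpha/20+C_\kappa\alpha^2 .
\]

For $M\ge1$, let $|\cdot|_*$ be the operator norm associated with the norm $M|y_1|+|y_2|$. By \eqref{eq:T},
\begin{align*}
|T_i|_*&\le\max\Big\{|1+\alpha A_i|+M\sqrt{1-\eps}\,|\bar\Gamma_i|,\ \tfrac12+|B_i|/M\Big\}\\
&\le|1+\alpha A_i|+2\alpha^2|A_i|^2+M\sqrt{1-\eps}\,|\bar\Gamma_i|+|B_i|/M .
\end{align*}
The second line holds because $|1+\alpha A_i|+2\alpha^2|A_i|^2\ge1/2$. Choose $\alpha$ small, then $M$ large, then $\eps$ close to $1$, so that $\|\,|T_i|_*\|_6\le1-\alpha/40$.

Separate the even and odd indices by Cauchy--Schwarz, and apply Lemma~\ref{lem:factor} to each family. Up to a negligible term, $\prod_{i<I}|T_i|_*$ has $L^3$ norm at most $(1-\alpha/40)^I$. This equals $(\ell_I/\ell_0)^\beta$ for some $\beta>0$.
\end{proof}

\subsection{Proof of Theorem \ref{th:pair}}

All $L^p$ norms of $Z_0$ are $O(\ell_0^{m/2})$. Lemma~\ref{lem:recursion} and Theorem~\ref{th:product} therefore give, for a slightly smaller $q>2$,
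\begin{equation}\label{eq:ZI}
\|Z_I\|_q\lesssim\ell_0^{m/2}(\ell_I/\ell_0)^\beta .
\end{equation}
It remains to pass from $(0,\Psi_I,0,0)$ to the physical background. We apply (B) twice.

\emph{Long sound waves.} Let $\Pi_*,n_*^\flat,n_*$ be the images of $\Pi,n^\flat,n$ under $e^{L_I^2\Delta}$. Apply (B) with the increment $(\Pi_*,0,n_*^\flat,0)$. The new density is $n_*$, and the new current is $j_*=\nabla^\perp\Psi_I-\partial_t\Pi_*$. The new pair is
\[
g_*=g_I+\frac{\Pi_*\cdot\nabla G_I-n_*^\flat g_I}{n_*},\qquad H_*=H_I+\Pi_*\partial_tg_I+j_*(g_*-g_I).
\]
The fields $\Pi_*$ and $\nabla G_I$ are moderate, and $1/n_*$ has bounded moments by Jensen's inequality. The derivatives $\nabla$, $\nabla^2$ and $\partial_t$ of $\Pi_*$, $n_*$ and $\nabla G_I$ are negligible. For the first two fields this follows from \eqref{eq:static} and the continuity equation, and for the third from Bernstein's inequality. In the same way $j_*$ is negligible, and so is
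\[
\partial_tg_I=\nabla\cdot H_I-\nabla^\perp\Psi_I\cdot\nabla G_I ,
\]
where we used \eqref{eq:transport}. Finally, $g_I/L_0$ is moderate, while $n_*^\flat$ and its derivatives $\nabla,\nabla^2,\partial_t$ are $O(L_0^{-25})$ in every $L^p$. We conclude that
\[
\nabla G_*-\nabla G_I,\qquad H_*-H_I,\qquad\nabla^2G_*,\qquad\partial_tg_*
\]
are all negligible.

\emph{The remaining scales.} Apply (B) with the increment $(\Pi',\psi',n^\flat-n_*^\flat,j^\flat)$, where $\Pi'=\Pi-\Pi_*$ and $\psi'=\psi-\Psi_I$. This yields an $m$-admissible pair $(g,H)$ for the physical background. By \eqref{eq:static}, $\Pi'$ and $\nabla\Pi'$ are $O(\sqrt{\ell_I})$ in every $L^p$. The same is true of
\[
\psi'=(1-P_I)(1-Q_{L_I^{25}})\xi+(1-P_I)(Q_{L_I^{25}}-Q)\xi .
\]
Indeed, \eqref{eq:static} bounds the first term, and the second is negligible by \eqref{eq:lowfast} and interpolation. Since $|\nabla n|\lesssim n$, the formulas in (B) show that, up to a negligible term,
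\[
|\nabla G|+|H|\lesssim\Big(1+|\psi'|+\frac{|\nabla\Pi'|+(1+|j|)|\Pi'|}{n}\Big)|Z_I| .
\]
The bracket is $O((\log\ell_0)^{3/2})$ in every $L^p$. The first estimate of the theorem follows from \eqref{eq:ZI}, after decreasing $q$ and $\beta$ by arbitrarily small amounts.

By Lemmas~\ref{lem:ops} and~\ref{lem:blocks}(a), each of $g,\cW,\sigma$ is $L_0^2=\lambda^{-1/5}$ times a moderate field. This gives the second estimate.\qed

\section{Proof of Theorems \ref{th:main} and \ref{th:fine}}\label{sec:proof}

Let $\lambda=1/t$. We take $\beta$, $q$ and the pairs from Theorem~\ref{th:pair}, and write $\cN=\|\nabla G\|_q+\|H\|_q$. We may assume that $\beta<1/4$. Lemma~\ref{lem:interp} is used with the exponent $r<2$ conjugate to $q$.

\begin{proof}[Proof of the lower bound \eqref{eq:lower}]
Take $m=0$, and let $k=|k|e_1$ with $0<|k|\le\sqrt\lambda$. Let $u_a(s)$ be the expectation of $\exp(\iota k\cdot Y_{s+\mathfrak e(t)})$, given the trajectories, for a tag that is on disk $a$ at time $s$. Then $|u|\le1$, and the backward equation reads
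\begin{equation}\label{eq:backward}
\dot u_a+(\cL u)_a=\lambda\big(u_a-e^{\iota k\cdot x_a}\big).
\end{equation}
Multiplying by $\bar u_a$ and averaging the real part gives $\cE(u)\le\lambda$. Hence also $\langle|\dot u|^2\rangle\lesssim\lambda$. The field $U=e^{-\iota k\cdot x}\tilde u$ is stationary and bounded by $1$. By Lemma~\ref{lem:interp},
\begin{equation}\label{eq:U}
\|\nabla\tilde u\|_r+\|\cJ_u\|_r+\|\nabla U\|_r+\|\partial_tU\|_r\lesssim\sqrt\lambda .
\end{equation}

We test \eqref{eq:backward} against $f=e^{-\iota k\cdot x}g$. The product $u_af_a$ is invariant, so
\[
|\langle u_a\dot f_a\rangle|=|\langle\dot u_af_a\rangle|\le|\cE(u,f)|+2\lambda\langle|f_a|\rangle\lesssim\sqrt\lambda\,\cN+\lambda\|g\|_q .
\]
On the other hand, \eqref{eq:transport} gives
\[
n\partial_tf+j\cdot\nabla f=\nabla\cdot(e^{-\iota k\cdot x}H)+\iota e^{-\iota k\cdot x}\,k\cdot(H-jg).
\]
Insert this into \eqref{eq:campbell}, integrate the first term by parts, and use \eqref{eq:U}. We obtain
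\[
\big|\E[U\,k\cdot(H-jg)]\big|\lesssim\sqrt\lambda\,\cN+\lambda\|g\|_q .
\]
Now $H-jg=e_1+\partial_t\cW+\nabla^\perp\sigma$. Another integration by parts and \eqref{eq:U} yield
\[
|k|\,|\E U|\lesssim\sqrt\lambda\,\cN+\lambda\big(\|g\|_q+\|\cW\|_q+\|\sigma\|_q\big)\lesssim\sqrt\lambda\,|\log\lambda|^{-\beta}.
\]

Let $\Phi(k)=\mathbf E\exp(\iota k\cdot Y_{\mathfrak e(t)})$. Campbell's formula gives $\E[nU]=\hat K(k)\Phi(k)$. Moreover, by \eqref{eq:background} and \eqref{eq:U},
\[
|\E[(n-1)U]|=\big|\E[n^\flat U-\Pi\cdot\nabla U]\big|\lesssim\sqrt{\lambda|\log\lambda|}.
\]
Therefore
\[
|\Phi(k)|\lesssim\frac{(\log t)^{-\beta}}{|k|\sqrt t},\qquad0<|k|\le t^{-1/2}.
\]
Let $0<\beta'<\beta$ and $R=\sqrt t\,(\log t)^{\beta'}$, and let $\mathfrak g$ be a standard Gaussian variable. The last bound shows that $\Phi(\mathfrak ge_1/R)\to0$ almost surely. By dominated convergence its mean, which equals $\mathbf E\exp(-(Y^1_{\mathfrak e(t)})^2/2R^2)$, tends to $0$. This is \eqref{eq:lower} with $\beta'$ in place of $\beta$.
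\end{proof}

\begin{proof}[Proof of the upper bound \eqref{eq:upper}]
Take $m=1$. We use a martingale decomposition of Kipnis--Varadhan type \cite{KV}. We have $G_a=x_a^1+g_a$, and the function $h_a=\dot G_a+(\cL G)_a$ is invariant and square integrable. Let $w_a(s)$ be the expectation of $\int_0^\infty e^{-\lambda s'}h_{a_{s+s'}}(s+s')\dd s'$, given the trajectories and $a_s=a$. Then $\dot w+\cL w=\lambda w-h$. By \eqref{eq:campbell}, \eqref{eq:transport} and Lemma~\ref{lem:interp},
\begin{align*}
\lambda\langle w^2\rangle+\cE(w)=\langle wh\rangle&=\E\big[-\nabla\tilde w\cdot H+\tilde w\,e_1\cdot j^\flat+\cJ_w\cdot\nabla G\big]-\cE(w,G)\\
&\lesssim\cN\,\cE(w)^{1/2}+\lambda^{5/2}\langle w^2\rangle^{1/2}.
\end{align*}
Hence $\lambda\langle w^2\rangle+\cE(w)\lesssim\cN^2+\lambda^4$. The process
\[
s\mapsto Y_s^1+(g+w)_{a_s}(s)-\lambda\int_0^sw_{a_{s'}}(s')\dd s'
\]
is a martingale, and its increment over $[0,t]$ has variance $2t\,\cE(G+w)$. The fluid seen from the tag is stationary and $\lambda t=1$, so
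\[
\mathbf E(Y_t^1)^2\lesssim\|g\|_2^2+\langle w^2\rangle+t\,\cE(G+w)\lesssim t^{2/3}+t\cN^2\lesssim t(\log t)^{1-2\beta}.
\]
By rotation invariance, \eqref{eq:upper} holds for large $t$. For bounded $t$ it follows from the elementary bound $\mathbf E|Y_t|^2\lesssim t+t^2$. It remains true when $\beta$ is decreased to $\beta'$, which completes the proof of Theorem~\ref{th:fine}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
If the first alternative fails, then $\Theta\equiv0$ by \eqref{eq:Thetanu}. Theorem~\ref{th:fine} then gives $(\log t)^{2\beta}\lesssim D(t)\lesssim(\log t)^{1-2\beta}$ for every $\beta<1/4$ and large $t$.
\end{proof}

\appendix
\section{Propagation estimates}\label{app}

Let $\mathsf B_R$ be the ball of radius $R$ around the origin. Given the initial configuration in $\mathsf B_R$, sample the configuration outside $\mathsf B_R$ twice, independently. This produces two copies of the fluid, each with law $\PP$. In this appendix a prime denotes the second copy. The proof of the first lemma is the usual decomposition of the dynamics into clusters, which goes back to Sinai \cite{Si}.

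\begin{lem}\label{lem:cone}
With probability at least $1-Ce^{-cR^{1/4}}$, the two copies coincide in $\mathsf B_{R/2}$ at all times $|t|\le R^{1/4}$.
\end{lem}

\begin{proof}
Put $V=R^{1/4}$. It suffices to consider large $R$ and positive times. We first show that, outside an event of probability $Ce^{-cV}$, no disk has speed above $V$ while it is in $\mathsf B_R$ during $[0,V]$. If some disk does, follow its current free flight backwards. There are three possibilities.

The flight may have started in $\mathsf B_{2R}$ at time $0$. This has probability at most $CR^2e^{-V^2/2}$.

The flight may have crossed $\mathsf B_{2R}\setminus\mathsf B_R$ after time $0$. Then
\[
\int_0^V\sum_{x_a\in\mathsf B_{2R}}|v_a|\mathbf 1_{|v_a|>V}\dd t\ge R .
\]
By stationarity, the left-hand side has mean at most $CVR^2e^{-V^2/4}$.

Finally, the flight may have started at a collision in $\mathsf B_{2R}$. Then, for all small $h$, at some time in $h\mathbb N\cap[0,V+1]$ there are two disks in $\mathsf B_{3R}$ with $|v_a|>V$ and $1\le|x_a-x_b|\le1+h(|v_a|+|v_b|)$. By stationarity and (G1), the expected number of such occurrences is at most $CVR^2e^{-V^2/4}$, uniformly in $h\le1$. Fatou's lemma gives the same bound for the probability of the third possibility.

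Next, join two disks if their centres are at distance at most $2$. By (G1), the probability that a self-avoiding path of $\lceil V\rceil$ steps starts in $\mathsf B_R$ is at most $z\pi R^2(4\pi z)^V$. Outside an event of probability $Ce^{-cV}$, there is therefore no such path at any of the times $l/(4V)\in[0,V]$, $l\in\mathbb N$.

Suppose that both copies have these two properties, and that they agree in $\mathsf B_r$, $r\le R$, at one of these times. The cluster of a disk in $\mathsf B_{r-2V-5}$ lies in $\mathsf B_{r-3}$, so it is the same in both copies. During the next time step, no disk travels more than $1/4$ inside $\mathsf B_R$. The cluster thus meets no other disk, and it evolves identically in the two copies. Hence they agree in $\mathsf B_{r-2V-6}$ throughout the step. After $\lceil4V^2\rceil$ steps the radius has decreased by $O(V^3)$, which is less than $R/2$.
\end{proof}

\begin{lem}\label{lem:cov}
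\begin{itemize}
\item[(a)] If $|x|\ge C(1+|t|)^4$, then $|\E[j(x,t)\otimes j(0,0)]|\lesssim|x|^{-4}$.
\item[(b)] Consider a fixed number of fields $h*j$, with space-time convolution, whose moments of each order are bounded uniformly in $L$. Suppose that, for every $l$, the kernels satisfy
\[
|h(x,t)|\le C_lL^{25}\big(1+L^{-25}|x|+L^{-2}|t|\big)^{-l}.
\]
Let $X$ be the $p$-th power, $p\ge1$, of the norm of a fixed matrix-valued polynomial in these fields. Then $|\Cov(X(x,0),X(0,0))|\lesssim L^{-1}$ for $|x|\ge3L^{27}$.
\end{itemize}
\end{lem}

\begin{proof}
Lemma~\ref{lem:cone}, the decay of $K$ and H\"older's inequality give, for all $r<\infty$ and $l$,
\begin{equation}\label{eq:jj}
\|j(x,t)-j'(x,t)\|_r\le C_{r,l}R^{-l},\qquad|x|\le R/4,\quad|t|\le R^{1/4}.
\end{equation}
If $\|X-X'\|_2\le\eta$, then $X$ is within $\eta$ in $L^2$ of its conditional expectation given the initial configuration in $\mathsf B_R$. Suppose that two variables have this property and bounded fourth moments, and translate one of them by at least $3R$. By (G3) and truncation, their covariance is $O(\eta+e^{-cR})$.

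Part (a) follows from \eqref{eq:jj} with $R=|x|/3$. For (b), take $R=L^{27}$. The part of $h$ outside $\{|x|\le L^{26},\ |t|\le L^3\}$ has $L^1$ norm smaller than any negative power of $L$, and \eqref{eq:jj} applies inside this set. Thus $\|h*j-h*j'\|_r\lesssim L^{-1}$ at the origin for every $r<\infty$. By H\"older's inequality $\|X-X'\|_2\lesssim L^{-1}$, and the claim follows.
\end{proof}

\end{document}
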